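\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem*{reftheorem}{Theorem}
\newtheorem*{refconj}{Conjecture}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorem2}{Theorem 2}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\VH}{V_{\mathbb{H}}}
\newcommand{\NH}{N_{\mathbb{H}}}
\newcommand{\dd}{\mathfrak{d}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\adj}{adj}
\title{A Sharp Volume Comparison for Large Balls in Universal Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For each $n\ge 3$ there is a radius $R_0(n)$ with the following property. If $(M^n,hyp)$ is a closed hyperbolic manifold and $g$ is a metric on $M$ with $\Vol(M,g)\le \Vol(M,hyp)$, then for every $R\ge R_0(n)$ the universal cover of $(M,g)$ contains an $R$-ball at least as large as an $R$-ball in hyperbolic space. It contains a strictly larger one unless $g$ is hyperbolic. This proves a conjecture of Guth, with the sharp constant, outside a bounded range of radii.
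\end{abstract}

\maketitle

For a Riemannian manifold $X$, write $V_X(R)$ for the supremum of the volumes of its balls of radius $R$, and abbreviate $V_{\Hn}$ to $\VH$. In \cite{Gu}, Guth proved that a metric on a closed hyperbolic manifold with $\Vol(M,g)<\delta(n)\Vol(M,hyp)$ satisfies $V_{(\tilde M,\tilde g)}(1)>\VH(1)$. Here $\delta(n)$ is a small constant. He conjectured that the constant can be taken to be $1$, at every radius. We prove this for all radii beyond a threshold that depends only on the dimension.

\begin{introtheorem}
For each $n\ge3$ there is a number $R_0(n)$ with the following property. Let $(M^n,hyp)$ be a closed hyperbolic manifold, and let $g$ be a metric on $M$ with $\Vol(M,g)\le\Vol(M,hyp)$. Then
$$V_{(\tilde M,\tilde g)}(R)\ge \VH(R)\qquad\text{for all } R\ge R_0(n).$$
If equality holds for one such $R$, then $g$ is isometric to $hyp$.
\end{introtheorem}

The threshold does not depend on $M$, on $g$, or on how close the two volumes are. We deduce Theorem 1 from a statement about maps.

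\begin{introtheorem}
Let $f:(M^n,g)\to M_0^n$ be a map of non-zero degree between closed connected oriented manifolds, where $n\ge3$ and $M_0$ is hyperbolic. Suppose that $\Vol(M,g)=|\deg f|\Vol(M_0)$. If $V_{(\tilde M,\tilde g)}(R)\le\VH(R)$ for some $R\ge R_0(n)$, then $g$ has constant curvature $-1$.
\end{introtheorem}

Rescaling gives some information at every radius.

\begin{introcorollary}
Let $(M^n,hyp)$ be a closed hyperbolic manifold with $n\ge 3$, and let $r>0$. If $\Vol(M,g)<\min(1,r/R_0)^n\Vol(M,hyp)$, then $V_{(\tilde M,\tilde g)}(R)>\VH(R)$ for all $R\ge r$.
\end{introcorollary}

\vskip5pt
\centerline{\bf Background on the conjecture}

The following statement is Conjecture 2 of \cite{Gu}.

\begin{refconj}[Guth]
If $(M^n,hyp)$ is a closed hyperbolic manifold and $\Vol(M,g)<\Vol(M,hyp)$, then $V_{(\tilde M,\tilde g)}(R)>\VH(R)$ for every $R>0$.
\end{refconj}

Most work on it has concerned weaker versions. Braun and Sauer \cite{BS} extended Guth's theorem to manifolds with non-zero simplicial volume. Guth asked whether one small constant works for all $R\ge1$. Karam \cite{K} showed that it does for surfaces. In higher dimensions, Balacheff and Karam \cite{BK}, Sabourau \cite{Sa}, and Alpert \cite{A} obtained the comparison for all $R\ge 1$ under additional hypotheses. Zhang \cite{Z} recently removed these hypotheses, with a small constant $\delta(n)$. For $n\ge3$, Corollary 1 with $r=1$ gives a new proof of this comparison theorem of Zhang.

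The conjecture itself was proved for $n=2$ by Chodosh and Vikman \cite{CV}, using uniformization. Theorem 1 is the analogue of their result in higher dimensions, but only for $R\ge R_0(n)$. We do not prove the conjecture for smaller radii, and we have not computed $R_0(n)$.

\vskip5pt
\centerline{\bf Relation to volume entropy}

Besson, Courtois, and Gallot \cite{BCG} proved that the hyperbolic metric minimizes volume entropy among metrics of the same volume. This gives the conjectured inequality for $R$ beyond a threshold that depends on $g$, and Guth asked for an estimate of that threshold. There are two difficulties. The entropy says nothing about any particular radius. Also, the gain in entropy tends to zero as $g$ approaches $hyp$, so we cannot afford any fixed error, however small. Each error in our proof has to be a small multiple of the amount by which $g$ fails to be hyperbolic.

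\vskip5pt
\centerline{\bf Outline of the proof}

We use the barycenter method of \cite{BCG}, with an exponential kernel cut off at radius $R$. We choose a map $F:M\to M_0$ that is its own barycenter. Maps of this kind were studied by Jost \cite{J}. The cut-off produces two terms in the Jacobian estimate. One involves the volume of the $R$-ball, and the other involves the geometry at unit scale. They cancel exactly for the hyperbolic metric, and both are divided by the mass of the kernel, which is typically of order $R$.

Let $\delta$ be, roughly, the squared $L^2$ distance from $dF$ to the rotations. The barycenter method gains a fixed multiple of $\delta$. To estimate the two cut-off terms, we pull back the geodesic flow of $M_0$ by $F$ and average over the resulting curves. This step is a relative of the averaging in \cite{CV}, where $F$ is replaced by a conformal map. The loss turns out to be a small multiple of $\delta$ when $R$ is large, so $\delta=0$.

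Sections 1 and 2 contain the estimates for barycenters and a way to discard the thin part of $M$. Section 3 constructs $F$. Section 4 applies the degree formula, and section 5 studies the pulled-back flow. The theorems are proved in section 6.

We write $\lambda=n-1$. The volume of a set $U$ is $|U|$, and its perimeter is $|\partial U|$. For a matrix $h$, we write $|h|$ for the Euclidean norm, $\|h\|$ for the operator norm, and $h^\circ$ for the trace-free part. For a measure, $\|\cdot\|$ is the total variation. The positive constants $C$ and $c$, and those implied by $O(\cdot)$, depend only on $n$.

\section{Barycenters}

Let $S(t)$ be the area of a sphere of radius $t$ in $\Hn$. Define
$$\beta=\lambda\VH/S,\qquad k=(1-\beta)S,\qquad \Theta(t)=\int_0^t\beta .$$
Then $0\le\beta<1$. Since $(e^{-\lambda t}\VH)'=e^{-\lambda t}k$, we have
\begin{equation}\label{model}
\NH:=e^{-\lambda R}\VH(R)=\int_0^Re^{-\lambda t}k(t)\,dt\le C.
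\end{equation}

Let $z,z'\in\Hn$ be at distance $t$, and let $u$ be the unit vector at $z$ pointing to $z'$. We write the gradient of $\Theta(\dist(z,z'))$ in $z$ as $-w$, and its Hessian as $I-K$. Explicitly,
$$w=\beta(t)u,\qquad K=\kappa(t)\,u\otimes u+(1-\kappa(t))I/n,\qquad \kappa=n\beta\coth t-\lambda .$$
The function $\Theta(\dist(\cdot,z'))$ is the average, for the visual measure at $z'$, of the Busemann functions vanishing at $z'$. Indeed, both are radial, vanish at $z'$, and have Laplacian $\lambda$. So $w$ and $K$ are the averages of $u_\theta$ and $u_\theta\otimes u_\theta$, where $u_\theta$ is the unit vector at $z$ pointing to $\theta\in\partial\Hn$. It follows that $\tr K=1$, that $0<K<I$, that $w\otimes w\le K$, and that $w$ and $K$ are $C$-Lipschitz in $z$. The formulas $k'=\lambda(\coth t-1)S$ and $\beta'=\lambda(1-\beta\coth t)$, together with $\lambda\ge2$, give
\begin{equation}\label{decay}
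\begin{gathered}
k,\ |k'|,\ |k''|\le Ce^{(\lambda-1)t},\qquad 1-\beta,\ |\beta'|,\ |\kappa'|\le Ce^{-t},\\
|K-\beta\, u\otimes u|\le C(1-\beta).
\end{gathered}
\end{equation}

Let $Y$ be a space whose points are assigned positions in $\Hn$. Let $p$ be a measure on $Y$ with mass $m\in(0,\infty)$ and finite first moment. Its \emph{barycenter} $\bary(p)$ is the point $z$ that minimizes the proper, strictly convex function $\int\Theta(\dist(z,y))\,dp(y)$. It is characterized by $\int w\,dp=0$. Inside such integrals, $\beta,u,w,K$ are always evaluated with $z$ the barycenter and $z'$ the position of $y$. We put $h=\frac1m\int K\,dp$.

We need the following algebraic inequality. It is false for $n=2$.

\begin{reftheorem}[{\cite[Appendix B]{BCG}}]
Let $n\ge3$. Every positive definite symmetric $n\times n$ matrix $h$ of trace $1$ satisfies
\begin{equation}\label{bcg}
\Big(\frac{\lambda}{\sqrt n}\Big)^n\frac{(\det h)^{1/2}}{\det(I-h)}\le 1-c|h^\circ|^2 .
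\end{equation}
\end{reftheorem}

\begin{lemma}\label{bar}
Let $p=p_x$ depend differentiably on a point $x$ of an oriented Riemannian $n$-manifold, and let $F(x)=\bary(p_x)$. Then
\begin{equation}\label{dF}
(I-h)\,dF=\frac1m\int w\otimes\nabla p .
\end{equation}
(a) If $\nabla p=g\,p$ and $\mathcal I=\frac1m\int|g|^2dp$, then
$$|\det dF|\le(\mathcal I/\lambda^2)^{n/2}\exp\Big(-c|h^\circ|^2-\frac1{2m}\int(1-\beta)\,dp\Big).$$
(b) Suppose that $\|h\|\le3/4$ and $\|p'-p\|\le\tau m$, where $\tau\le c$. Replacing $p$ by $p'$ changes the barycenter, $h$, and $\frac1m\int(1-\beta)dp$ by $O(\tau)$. If also $\|\nabla p\|\le Cm$ and $\|\nabla p'-\nabla p\|\le\tau m$, then it changes $\det dF$ by $O(\tau)$.
\end{lemma}

\proof Differentiating $\int w\,dp=0$ gives \eqref{dF}. Let $h_w=\frac1m\int w\otimes w\,dp$. By Cauchy--Schwarz, the determinant of the right side of \eqref{dF} has absolute value at most $(\det h_w)^{1/2}(\mathcal I/n)^{n/2}$. Since $0\le h_w\le h\le I$, we have $\det h_w\le e^{-\tr(h-h_w)}\det h$. Also $\tr(h-h_w)=\frac1m\int(1-\beta^2)dp$. Now (a) follows from \eqref{bcg}.

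In (b), the convex function that defines $\bary(p')$ has gradient $O(\tau m)$ at $\bary(p)$. Its Hessian is at least $m/8$ on a ball of radius $c$ around that point. So the barycenter moves by $O(\tau)$. The rest follows from \eqref{dF} and the Lipschitz bounds for $\beta$, $w$ and $K$. \endproof

Part (a) is not sharp for a kernel with a cut-off. For that purpose we use the next lemma, which also measures the distance from the case of equality. Below, $O$ denotes an orientation-preserving linear isometry whenever it is not followed by a parenthesis.

\begin{lemma}\label{alg}
Let $\mu$ be a measure on pairs $(u,v)$ of unit vectors in $\mathbb R^n$. Put $Q=\int u\otimes u\,d\mu$ and $A=\int u\otimes v\,d\mu$. Let $h$ be symmetric of trace $1$, and put $D=\lambda(I-h)^{-1}A$. If $h$ and $Q$ are within a small dimensional constant of $I/n$, then for some $O$,
$$\det D\le 1+n(\tr Q-1)+C|h-Q|^2-c\Big(|D-O|^2+\int|u-Ov|^2d\mu\Big).$$
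\end{lemma}

\proof All the quantities are bounded and $\tau=\tr Q$ is close to $1$, so we may assume that $\det A>0$. Let $P=\int v\otimes v\,d\mu$. By Cauchy--Schwarz, $A=Q^{1/2}BP^{1/2}$ with $\|B\|\le1$. Let $O$ be the orthogonal factor in the polar decomposition of $B$, and let $\sigma$ be the least singular value of $B$. Put $\hat Q=Q/\tau$, $\hat P=P/\tau$, and $E=1-\sigma+|\hat Q^\circ|^2+|\hat P^\circ|^2$. We have
$$\det D=\tau^n\cdot\det B\cdot(\det n\hat P)^{1/2}\cdot\Big(\frac{\lambda}{\sqrt n}\Big)^n\frac{(\det\hat Q)^{1/2}}{\det(I-\hat Q)}\cdot\frac{\det(I-\hat Q)}{\det(I-h)} .$$
The three middle factors are at most $\sigma$, $1-c|\hat P^\circ|^2$, and $1-c|\hat Q^\circ|^2$. On matrices of trace $1$, the function $\log\det(I-\cdot)$ has a critical point at $I/n$. Since $|\tau-1|\le C|h-Q|$, the logarithm of the last factor is at most $C|h-Q|(|\hat Q^\circ|+|h-Q|)$. Therefore
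$$\det D\le\tau^n\exp(C|h-Q|^2-cE)\le1+n(\tau-1)+C|h-Q|^2-c'E .$$

It remains to bound $|D-O|^2+\int|u-Ov|^2d\mu$ by $C(E+|h-Q|^2)$, and we may assume that $E$ is small. Then $P$ and $Q$ both equal $(\tau/n)I+O(\sqrt E)$, and $|B-O|\le CE$. This gives the bound for $D-O$. The other bound follows from
$$\int|Q^{-1/2}u-OP^{-1/2}v|^2d\mu=2n-2\tr(O^TB)\le2n(1-\sigma).$$
\endproof

\section{The thin part}

We now begin the proof of Theorem 2. The image of $\pi_1(M)$ has finite index in $\Gamma=\pi_1(M_0)$. After replacing $M_0$ by a finite cover and choosing orientations, we may assume that $f_*$ is onto and $\deg f>0$. From here until the end of that proof, $\tilde M$ denotes the cover of $M$ corresponding to $\ker f_*$. Its balls are no larger than those of the universal cover. We lift $f$ to an equivariant map $\tilde f:\tilde M\to\Hn$.

The group $\Gamma$ is residually finite \cite{M}. By passing to a finite-index subgroup, we may assume that every non-trivial element moves every point of $\tilde M$ by more than $10$. We write $\rho=\rho(x,y)$ for the distance in $\tilde M$, and $V(x,r)$ for the volume of a ball in $\tilde M$. We identify invariant functions and sets with their images in $M$. Our hypotheses are
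\begin{equation}\label{hyp}
|M|=\deg f\cdot|M_0|,\qquad V(x,R)\le\VH(R)\ \text{ for all }x.
\end{equation}

The proof uses parameters $c_1,\eta,L,\epsilon,R$, chosen in this order. The numbers $c_1,\eta,\epsilon$ are small, and $L,R$ are large. Each requirement on a parameter involves only $n$ and the earlier parameters. The constants $C,c$ never depend on $\eta,L,\epsilon,R$.

The \emph{thick part} of $M$ is $T=\{x:V(x,1)>\eta\}$. We cut the rest of $M$ into small pieces. Removing balls with small boundary is an idea of Gromov \cite{G}; see also \cite{W}.

\begin{lemma}\label{carve}
There are disjoint sets $D_i$ of finite perimeter which cover almost all of $M\setminus T$. The closure of each one lies in an open ball of radius $1/4$ centered in $M\setminus T$. Their union $U$ satisfies
$$\sum_i|D_i|^{1/(2n)}|\partial D_i|\le C\eta^{1/(2n)}|U| .$$
\end{lemma}

\proof Let $\eta_l=2^{-l}\eta$ and $r_l=\frac18(1+2^{-l/(4n)})$ for $l\ge0$. We remove the pieces in stages. Let $M'$ be the part of $M$ not yet removed. At the start of stage $l$, we will have $|B(x,r_l)\cap M'|\le\eta_l$ for all $x\notin T$. This is true for $l=0$.

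During stage $l$, suppose that some $x\notin T$ has $|B(x,r_{l+1})\cap M'|>\eta_{l+1}$. By the coarea formula, we can choose a generic $r\in(r_{l+1},r_l)$ so that $\Sigma_i=\partial B(x,r)\cap M'$ has area at most $\eta_l/(r_l-r_{l+1})$. We remove $D_i=B(x,r)\cap M'$. Then $\eta_l/2<|D_i|\le\eta_l$, and the area of $\Sigma_i$ is at most $C2^{l/(4n)}|D_i|$. The stage ends after finitely many steps. After all the stages, what remains meets each ball $B(x,1/8)$, $x\notin T$, in a null set.

Each cut adds at most twice its area to the total perimeter. So $\sum_{i\le j}|\partial D_i|\le2\sum_{i\le j}\operatorname{Area}\Sigma_i$ for every $j$. Let $l(i)$ be the stage of $D_i$. The weights $\eta_{l(i)}^{1/(2n)}$ are non-increasing, so summation by parts gives
$$\sum_i\eta_{l(i)}^{1/(2n)}|\partial D_i|\le2\sum_i\eta_{l(i)}^{1/(2n)}\operatorname{Area}\Sigma_i\le C\eta^{1/(2n)}\sum_i|D_i| .$$
\endproof

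The next lemma will show that the pieces contribute little to the degree. It uses the isoperimetric inequality in Hilbert space \cite{G,W}: an integral $(n-1)$-cycle of mass $a$ bounds an integral $n$-current of mass at most $Ca^{n/(n-1)}$. The barycenter map is applied to currents in a similar way in \cite{So}.

\begin{lemma}\label{fill}
Let $(Y,dy)$ be a measure space whose points have positions in a bounded subset of $\Hn$. Let $D\subset M$ have finite perimeter. Let $\Phi$ be a Lipschitz map from a neighborhood of $\bar D$ to the unit sphere of $L^2(Y)$, with $\|d\Phi\|\le\ell$. Then $F=\bary(\Phi^2dy)$ satisfies
$$\Big|\int_D\det dF\Big|\le C\ell^n|D|^{1/n}|\partial D| .$$
\end{lemma}

\proof Add an atom to $Y$, with corresponding unit vector $e$. For $\Psi\in L^2(Y)$, the vector $\Psi'=\Psi+(1-\|\Psi\|)_+e$ has norm at least $1/2$. So $\Psi\mapsto\bary(\Psi'^2)$ is a Lipschitz map on all of $L^2(Y)$ with bounded image. By Lemma \ref{bar}(a), it increases $n$-dimensional volume by a factor of at most $C$. Hence the integral is at most $C\ell^n|D|$.

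Now fill $\Phi_\#\partial D$ by the isoperimetric inequality, and push the filling into $\Hn$. The result equals $F_\#D$, because a compactly supported $n$-current in $\Hn$ is determined by its boundary. So the integral is also at most $C(\ell^{n-1}|\partial D|)^{n/(n-1)}$. We take the geometric mean of the two bounds, with weights $1/n$ and $(n-1)/n$. \endproof

\section{A map that is its own barycenter}

For $x\in\tilde M$, we define a measure $p=p_0+p_1$ on the disjoint union $Y$ of two copies of $\tilde M$. On the first copy, put
$$q_0=e^{-\lambda\rho}1_{\rho<R}\,dy,\qquad e_0=e^{-\lambda R}1_{\rho<R}\,dy,\qquad p_0=q_0-e_0 .$$
The hypothesis \eqref{hyp} says that $\|e_0\|\le\NH$. Let $\bar m(x)=\|q_0\|$. Splitting $B(y,R)$ into the parts inside and outside $B(x,R)$, we see that
\begin{equation}\label{harnack}
\bar m(y)\le e^{2\lambda}(\bar m(x)+\NH)\qquad\text{if }\rho(x,y)\le2 .
\end{equation}

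In hyperbolic space, $\bar m$ is of order $R$. We call $x$ \emph{light} if $\bar m(x)\le\epsilon R$, and \emph{heavy} otherwise. The purpose of $p_1$ is to add mass near the light points. Let $\chi$ be the indicator function of $\{\bar m\le2e^{2\lambda}\epsilon R\}$. Let $\phi(\rho)=e^{-\lambda\rho}(1-\rho/R)_+^2$ for $\rho\ge2$, and $\phi(\rho)=\phi(2)$ for $\rho\le2$. On the second copy of $\tilde M$, put
$$p_1=\Lambda\,\chi(y)\phi(\rho)\,dy,\qquad \Lambda=4e^{2\lambda}L/\eta .$$
The total mass $m=\|p\|$ satisfies $\bar m-\NH\le m\le(1+\Lambda)\bar m$.

Let $v=-\nabla_x\rho$, a unit vector at $x$ for almost every $y$. Then $\nabla p=\lambda v\,q$, where $q=q_0+1_{\rho>2}\,p_1+e_1$, and $e_1$ is a non-negative measure with
$$\|e_1\|\le E_1(x):=\frac\Lambda R\int\chi\,dq_0 .$$
Let $T_1$ be the closed $1$-neighborhood of $T$.

\begin{lemma}\label{mass}
At a heavy point, $m\ge\epsilon R/2$. At a light point of $T_1$, we have $p_1(\rho\le2)\ge L$ and $E_1\le1$. At every point of $T_1$, we have $m\ge L$ and $E_1\le m/L$.
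\end{lemma}

\proof We take $\epsilon\le1/\Lambda$ and then $R$ large. At a heavy point, $m\ge\bar m/2\ge\epsilon R/2\ge L$, and $E_1\le\Lambda\bar m/R\le m/L$. At a light point, $E_1\le\Lambda\epsilon\le1$, and $\chi=1$ on $B(x,2)$ by \eqref{harnack}. If $x\in T_1$, this ball has volume at least $\eta$, and $\Lambda\phi(2)\eta\ge L$. \endproof

\begin{lemma}\label{fixed}
There is an equivariant $C^1$ map $F:\tilde M\to\Hn$ with the following property. If we place a point $y$ of the first copy of $\tilde M$ at $F(y)$, and a point $y$ of the second copy at $\tilde f(y)$, then $F(x)=\bary(p_x)$ for all $x$.
\end{lemma}

\proof We minimize the energy
$$\mathcal E=\int_M\Big[\frac12\int\Theta\big(\dist(F(x),F(y))\big)\,dp_0(y)+\int\Theta\big(\dist(F(x),\tilde f(y))\big)\,dp_1(y)\Big]dx .$$
At first we allow each $F(x)$ to be a probability measure $\nu_x$ on $\Hn$, depending measurably and equivariantly on $x$. The two terms are then averaged against $\nu_x\times\nu_y$ and $\nu_x$.

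Fix a large compact set $X\subset\tilde M$, containing a fundamental domain and its translates by generators $\gamma_i$ of $\Gamma$. The function $\Theta$ grows linearly. Applying the triangle inequality along chains of small balls, we see that a bound on $\mathcal E$ bounds the mean distance between $\nu_x$ and $\nu_y$ for $x,y\in X$. So it bounds the mean distance from $\nu_x$ to some point $z_0$, and hence each $\dist(z_0,\gamma_iz_0)$. Since $\Gamma$ fixes no point at infinity, $z_0$ lies in a bounded set. Therefore the measures $dx\,d\nu_x$ of a minimizing sequence are tight. The energy is lower semicontinuous under weak convergence, so there is a minimizer.

The kernel of $p_0$ is symmetric in $x$ and $y$. Hence the first variation shows that almost every $\nu_x$ is supported at the minimum of the strictly convex function defining the barycenter. So $\nu_x$ is a point mass at a point $F(x)$, and $F(x)=\bary(p_x)$ almost everywhere. We use this equation to define $F$ everywhere. By dominated convergence, $\int w\,dp_x$ is $C^1$ in $(x,z)$. The implicit function theorem shows that $F$ is $C^1$. \endproof

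We fix this map and write $J=\det dF$. By \eqref{dF}, $dF=\lambda(I-h)^{-1}A$, where $A$ and $Q$ are the matrices of Lemma \ref{alg} for the measure $\mu=\beta q/m$. Define
$$N=\int(1-\beta)\,dq_0,\qquad N_1=p_1(\rho\le2)+\int_{\rho>2}(1-\beta)\,dp_1 .$$
Subtracting $p$ from $q$, and using \eqref{decay} and $\int w\,dp=0$, we get
\begin{align}
m(\tr Q-1)&\le\|e_0\|-N-N_1+E_1,\label{trace}\\
m(h-Q)&=\int(K-\beta\,u\otimes u)\,dq_0-\int K\,de_0+O(N_1+E_1),\label{diff}\\
\int w\,dq&=\int w\,de_0+O(N_1+E_1).\label{mean}
\end{align}
The terms $\|e_0\|$ and $N$ are the two cut-off terms from the introduction. If $F$ is an isometry, both equal $\NH$.

We will work with the sets
\begin{align*}
\Omega&=\{x:\dist(x,T)<1,\ \|h\|<3/4\},\\
G&=\{x\in T\setminus U:\ |h^\circ|\le c_1,\ N+N_1\le c_1m\}.
\end{align*}
On $\Omega$, Lemma \ref{mass} gives $\|q\|\le Cm$. So $|dF|$, $|\nabla m|/m$, and the local Lipschitz constant of $\|h\|$ are at most $C$ there. We take $c_1$ small enough that $\|h\|<1/2$ on $G$. Then $G\subset\Omega$ and $\dist(G,M\setminus\Omega)\ge c$.

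On $G$, \eqref{diff} gives $|h-Q|\le C(c_1+1/L)$, so Lemma \ref{alg} applies. Define
$$\dd=\min_O\Big(|dF-O|^2+\frac1m\int\beta|u-Ov|^2dq\Big),\qquad j=J-1\qquad\text{on }G,$$
and $\dd=1$, $j=0$ off $G$. Both functions are bounded by $C$. Our goal is to prove that
$$\delta:=\int_M\dd$$
is zero.

\section{The degree inequality}

We have no good bound for $J$ outside $G$. In this section we modify $F$ to get around that problem.

\begin{lemma}\label{degree}
We have
$$\int_Mj\ \ge\ c\,|M\setminus G|-\frac CL\,\big|\{x:V(x,1/2)\le\eta\}\big| .$$
\end{lemma}

\proof We first soften the edge of the kernel. Let $r=(1-e^{-\lambda(R-\rho)})e_0$ and $p^s=p-r$. We have $\|r\|+\|\nabla r\|\le C$. For $\rho<R$, the density of $p_0-r$ is
$$\psi=4e^{-\lambda R}\sinh^2\big(\lambda(R-\rho)/2\big),\qquad\text{and}\qquad\psi'^2/\psi=\lambda^2(\psi+4e^{-\lambda R}).$$
Also $\phi'^2/\phi\le\lambda^2\phi+(C/R)e^{-\lambda\rho}$ for $2<\rho<R$. By Lemma \ref{mass}, the quantity $\mathcal I$ of Lemma \ref{bar} for the family $p^s$ satisfies
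\begin{equation}\label{fisher}
\mathcal I\le\lambda^2\big(1-p_1(\rho\le2)/m+C/L\big)\qquad\text{on }T_1 .
\end{equation}

Choose cut-off functions with gradients at most $C$, as follows. Let $\theta_1:T\to[0,1]$ be a function of $\|h\|$ which is $0$ for $\|h\|\le1/2$ and $1$ for $\|h\|\ge3/5$. Let $\theta_2:M\to[0,1]$ be $1$ within distance $1/4$ of $M\setminus T$, and $0$ at distance $1/2$ or more. Put $\theta=\max(\theta_1,\theta_2)$ on $T$, and $\theta=1$ off $T$. Let $\theta_3:M\to[0,\pi/2]$ be $0$ on $T$ and $\pi/2$ off $T_1$. On a third copy of $\tilde M$, placed by $\tilde f$, let $p_2=(1-\rho)_+^{2n^2}dy$. Define
$$p'=\cos^2\theta_3\,\frac{p-\theta r}{\|p-\theta r\|}+\sin^2\theta_3\,\frac{p_2}{\|p_2\|},\qquad F'=\bary(p'),\qquad J'=\det dF' .$$
The map $F'$ is Lipschitz and equivariant, so it is homotopic to $f$. By \eqref{hyp}, $\int_MJ'=|M|$. We estimate this integral separately on $U$ and on $T\setminus U$.

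Near a piece $D=D_i$, we have $\theta=1$. Let $\Phi$ be the square root of the density of $p'$. By \eqref{fisher}, the first summand of $p'$ contributes at most $C$ to $\|d\Phi\|$. By H\"older's inequality, the second contributes at most
$$C+C\sin\theta_3\cdot\big(V(x,1)/V(x,1/2)\big)^{1/(2n^2)} .$$
Where $\theta_3\ne0$ we have $V(x,1)\le\eta\le 1$. Also $D\subset B(x,1/2)$ and $|D|\le 1$. So $\|d\Phi\|\le C|D|^{-1/(2n^2)}$. Lemmas \ref{fill} and \ref{carve} now give
$$\int_UJ'\le C\sum_i|D_i|^{1/(2n)}|\partial D_i|\le C\eta^{1/(2n)}|U|\le|U|/2,$$
provided $\eta$ is small.

Next consider $x\in T\setminus U$, where $F'=\bary(p-\theta r)$. If $\|h\|>3/5$, then $F'=\bary(p^s)$ near $x$. Lemma \ref{bar}(b), applied to $p^s$, shows that the matrix $h$ of $p^s$ has norm at least $1/2$. So $J'\le1-c$ by Lemma \ref{bar}(a) and \eqref{fisher}.

If $\|h\|\le3/5$, then Lemma \ref{bar}(b) shows that $J$, $J'$, and the Jacobian of $\bary(p^s)$ differ by $O(1/L)$. Lemma \ref{bar}(a) and \eqref{fisher} then give
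$$J'\le\exp\big(-c|h^\circ|^2-c(N+N_1)/m\big)+C/L .$$
For large $L$, this is at most $1-c$ unless $x\in G$.

Finally, at almost every point of $G$, either $J'=J$, or else $\theta_2>0$. In the second case $J'\le J+C/L$ and $V(x,1/2)\le\eta$. Adding these estimates proves the lemma. \endproof

\section{Pulling back geodesics}

We now estimate the cut-off terms. Part (iii) below is where the upper bound on the volumes of $R$-balls is used most seriously: the trivial estimate has $R^2$ in place of $R^{3/2}$, and that would not be enough.

\begin{lemma}\label{lines}
There are functions $a,\zeta$ on $M$ and a number $c_0$, with $|a|\le C\zeta$, $\zeta\le C$, $|c_0|\le C$, and $N^+:=N-\NH+a\ge0$, which have the following properties.

(i) At almost every point, and for every $O$,
\begin{align*}
\NH-\|e_0\|+\Big|\int K^\circ de_0\Big|+\Big|\int w\,de_0\Big|&\le C\zeta,\\
\Big|\int(K-\beta\,u\otimes u)^\circ dq_0\Big|&\le C(\zeta+N^+),\\
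\Big|\int(1-\beta)v\,dq_0\Big|&\le C(\zeta+N^+)+C\Big(\int\beta|u-Ov|^2dq_0\Big)^{1/2}.
\end{align*}

(ii) The set $\{x:V(x,1/2)\le\VH(1/2)/2\}$ has volume at most $C\delta$.

(iii) $\int_M\zeta^2\le CR^{3/2}\delta+CR\max(0,-\int_Mj)$.

(iv) For every Lipschitz function $\omega:M\to[0,1]$,
$$\int_M\omega\,(a-c_0j)\le C\delta+C\int_\Omega|\nabla\omega|^2 .$$
The constants do not depend on $c_1$.
\end{lemma}

\proof Apart from \eqref{hyp}, we use only these facts: $|dF|\le C$ on $\Omega$; $\dist(G,M\setminus\Omega)\ge c$; $\dist(dF,SO(n))^2\le\dd\le C$ on $G$; and $\dd=1$ off $G$. So we may assume that $F$ is smooth. Indeed, we can approximate $F$ in $C^1$ by smooth maps, replacing $\dd$ by $2\dd+o(1)$ on $G$. The integrals in (i) converge uniformly, and we pass to weak limits of $a$ and $\zeta$.

\smallskip
\emph{Step 1. The flow.} Let $\mathcal S$ be the bundle of pairs $\xi=(x,u)$, where $x\in M$ and $u$ is a unit vector at $F(x)$. Let $du$ be the uniform probability measure on a fiber, and write $\langle\cdot\rangle$ for the integral with respect to $dx\,du$.

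There is a natural map from $\mathcal S$ to the unit tangent bundle of $M_0$, with Jacobian $J$. Contract the Liouville form with the geodesic vector field, and pull back this closed form to $\mathcal S$. The result corresponds to a vector field $X$ that preserves $dx\,du$. The image of $X$ is $J$ times the geodesic field. Its projection to $M$ is $\adj(dF)u$, where $\adj$ is the adjugate.

Choose a smooth function $\alpha:\mathcal S\to[1/2,C]$ equal to $(1+|\adj(dF)u|^2)/2$ over $\Omega$. Let $\xi_t=(x_t,u_t)$ be the flow of $X/\alpha$. It preserves $\alpha\,dx\,du$, and therefore $\langle\dd(x_t)\rangle\le C\delta$ for all $t$. Define $b=J/\alpha$ over $\Omega$, and $b=1$ elsewhere. While $x_t\in\Omega$, the point $x_t$ moves with speed at most $1$, and $F(x_t)$ moves along a geodesic with signed speed $b$.

Identify the tangent spaces by the rotation nearest to $dF$, and write $dF=I+D$. Up to errors $O(|D|^2)$, we have $J=1+\tr D$, $\alpha=1+\tr D-Du\cdot u$, and $b=1+Du\cdot u$. So at every point of $M$,
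\begin{equation}\label{taylor}
\begin{gathered}
|\alpha-1|+|b-1|\le C\sqrt\dd,\\
\int(\alpha-1)\,du=\frac\lambda nj+O(\dd),\qquad\int(b-1)\,du=\frac jn+O(\dd).
\end{gathered}
\end{equation}

An orbit that is not over $\Omega$ throughout $[0,t]$ either starts outside $G$, or spends time at least $c$ outside $G$ during $[0,t]$. So such orbits have measure at most $C(1+t)\delta$. For $\omega$ as in (iv), it follows that $\langle|\omega(x_t)-\omega(x)|^2\rangle\le C(1+t)^2(\delta+\int_\Omega|\nabla\omega|^2)$.

Let $g$ be $\alpha-1$ or $b-1$. Inserting the factor $\alpha(\xi)$ in an integral of $\omega g$ along the flow costs $O(\delta)$, by \eqref{taylor} and Cauchy--Schwarz. So the invariance of $\alpha\,dx\,du$ gives
\begin{equation}\label{transport}
\langle\omega(x)g(\xi_t)\rangle=\langle\omega g\rangle+O\Big((1+t)^2\Big(\delta+\int_\Omega|\nabla\omega|^2\Big)\Big).
\end{equation}
When $\omega=1$, the error is just $O(\delta)$.

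\smallskip
\emph{Step 2. Polar coordinates.} For $0<t<R$, put $s=\int_0^tb(\xi_\sigma)\,d\sigma$. Call $(\xi,t)$ \emph{regular} if the orbit lies over $\Omega$ during $[0,t]$, if $\int_0^t|b-1|<t/2$, and if $J(x_t)\ne0$. For each $t$, the irregular pairs have measure at most $C(1+t)\delta$.

Fix $x\in\tilde M$ and lift the flow. Let $\Psi(u,t)=x_t$. For a regular pair, $\rho(x,x_t)\le t$, $s>t/2$, and $F(x_t)=\exp_{F(x)}(su)$. The map $\Psi$ is injective on regular pairs. To see this, note that $F(x_t)$ determines $u$ and $s$. If $\Psi(u,t')=\Psi(u,t)$ with $t'<t$, then the lifted orbit has period $t-t'$, and $b$ has integral zero over a period. Whole periods fill at least half of $[0,t]$, so $\int_0^t|b-1|\ge t/2$. This is a contradiction.

The Jacobian of $F\circ\Psi$ with respect to $du\,dt$ is $S(s)J(x_t)/\alpha(\xi_t)$. So the Jacobian of $\Psi$ is $W S(t)$, where
$$W=\frac{S(s)}{S(t)\alpha(\xi_t)} .$$
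For regular pairs, put $Z=\min(1,|\log W|+|\log\alpha(\xi_t)|)$. For irregular pairs, put $W=0$ and $Z=1$. If $Z<1$, then $|s-t|\le Z$, because $(\log S)'\ge1$. In all cases $1_{Z<1}W=1+O(Z)$.

Let $\pi$ be the probability measure $S(t)\,dt\,du/\VH(R)$ on $0<t<R$. Define
$$\zeta_1(x)=\int_0^R\!\!\int e^{-t}Z\,du\,dt,\qquad\zeta_2(x)=\int Z\,d\pi,\qquad\zeta=\zeta_1+\zeta_2 .$$

\smallskip
\emph{Step 3. Proof of (ii) and (iii).} Put
$$\ell=\lambda(s-t)\coth t-(\alpha(\xi_t)-1),\qquad\mathcal D=\dd(x_t)+\frac1t\int_0^t\dd(x_\sigma)\,d\sigma .$$
We have $\mathcal D\le C$, $\langle\mathcal D\rangle\le C\delta$, $|s-t|\le Ct\sqrt{\mathcal D}$, and $|\ell|\le C(1+t)\sqrt{\mathcal D}$. For regular pairs, $\log W=\ell+O(\mathcal D)$, because $|(\log S)''|\le C/t^2$ on $[t/2,\infty)$. Hence
\begin{equation}\label{Z}
\langle Z^2\rangle\le C(1+t)^2\delta,\qquad\text{and so}\qquad\int_M\zeta_1^2\le C\delta .
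\end{equation}
By Step 2, $V(x,1/2)\ge\VH(1/2)-C\zeta_1(x)$. This proves (ii).

Step 2 and \eqref{hyp} also give $\int W\,d\pi\le1$ for every $x$. The inequality $e^y-1-y\ge c\min(1,y^2)$ shows that for all pairs, regular or not,
$$cZ^2\le(W-1)-\ell+C\mathcal D+(2+|\ell|)1_{\rm irregular} .$$
We integrate with respect to $dx\,d\pi$. The first term contributes at most $0$. For the second, \eqref{taylor} and \eqref{transport} give
$$\langle\ell\rangle=\frac\lambda n(t\coth t-1)\int_Mj+O((1+t)\delta),$$
and the coefficient of $\int j$ lies in $[0,R]$. The third term contributes $O(\delta)$. By Cauchy--Schwarz, the last contributes at most $CR\delta+CR\sqrt\delta\sqrt{R\delta}$. This bounds $\int\zeta_2^2$ and proves (iii).

\smallskip
\emph{Step 4. Proof of (i).} Let $q'$ and $e'$ be the images under $\Psi$ of the measure $1_{Z<1}WS(t)\,dt\,du$, multiplied by $e^{-\lambda t}$ and $e^{-\lambda R}$ respectively. By Step 2, $q'\le q_0$ and $e'\le e_0$. Define
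$$a=\NH-\int(1-\beta)\,dq'=\int_0^R\!\!\int e^{-\lambda t}\Big(k(t)-1_{Z<1}\frac{k(s)}{\alpha(\xi_t)}\Big)du\,dt .$$
The second equality uses \eqref{model}. By \eqref{decay}, $|a|\le C\zeta_1$. Also $N^+=\int(1-\beta)\,d(q_0-q')\ge0$.

We have $\NH-C\zeta_2\le\|e'\|\le\|e_0\|\le\NH$. So in the first line of (i), we may replace $e_0$ by $e'$ at a cost $O(\zeta_2)$. The integrands are then $\kappa(s)(u\otimes u)^\circ$ and $\beta(s)u$. Replacing $s$ by $t$, and $1_{Z<1}W$ by $1$, costs another $O(\zeta_2)$. The resulting integrals vanish by symmetry.

In the other two lines, the integrands are $O(1-\beta)$. So we may replace $q_0$ by $q'$ at a cost $O(N^+)$. The same symmetry argument, with the decay in \eqref{decay}, shows that $(\kappa-\beta)(u\otimes u)^\circ$ and $(1-\beta)u$ have $q'$-integrals $O(\zeta_1)$. This proves the second line. For the third, we use
$$\int(1-\beta)|u-Ov|\,dq'\le\Big(\int\beta|u-Ov|^2dq_0\Big)^{1/2}\Big(\int\frac{(1-\beta)^2}\beta\,dq'\Big)^{1/2}.$$
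The last integral is at most $C$, because $s>t/2$ and $W\le e$ when $Z<1$.

\smallskip
\emph{Step 5. Proof of (iv).} By \eqref{decay}, for all pairs,
$$1_{Z<1}\frac{k(s)}{\alpha(\xi_t)}=k(t)+k'(t)(s-t)-k(t)(\alpha(\xi_t)-1)+O\big((1+t)e^{(\lambda-1)t}Z^2\big).$$
Substitute this in the formula for $a$, multiply by $\omega$, and integrate over $M$. The error term contributes $O(\delta)$ by \eqref{Z}. We evaluate the linear terms by \eqref{transport} and \eqref{taylor}. The errors grow polynomially in $t$ and carry a factor $e^{-t}$, so they are integrable. We obtain (iv) with
$$c_0=\frac1n\int_0^Re^{-\lambda t}\big(\lambda k(t)-tk'(t)\big)\,dt .$$
\endproof

\section{The sharp comparison}

We can now put the estimates together.

\begin{theorem2}
Let $f:(M^n,g)\to M_0^n$ be a map of non-zero degree between closed connected oriented manifolds, where $n\ge3$ and $M_0$ is hyperbolic. Suppose that $\Vol(M,g)=|\deg f|\Vol(M_0)$. If the $R$-balls in the universal cover of $M$ have volume at most $\VH(R)$ for some $R\ge R_0(n)$, then $g$ has constant curvature $-1$.
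\end{theorem2}

\proof We take $\eta\le\VH(1/2)/2$. Lemma \ref{degree} and Lemma \ref{lines}(ii),(iii) give
\begin{equation}\label{lower}
\int_Mj\ge c|M\setminus G|-C\delta/L,\qquad\int_M\zeta^2\le CR^{3/2}\delta .
\end{equation}
We need an upper bound for $\int j$. Put
$$\gamma=(N^++N_1)/m,\qquad\Delta=\delta+\int_G\gamma .$$

\smallskip
\emph{The pointwise estimate.} On $G$ we have $\gamma\le2c_1$ for large $L$. By \eqref{trace}, \eqref{diff}, and Lemma \ref{lines}(i),
$$\tr Q-1\le(a+E_1)/m-\gamma,\qquad|h-Q|\le C(\zeta+E_1)/m+C\gamma .$$
Here the trace of the main terms in \eqref{diff} is $N^+-a+\NH-\|e_0\|$. We apply Lemma \ref{alg}. We choose $c_1$ so small that the resulting term $C\gamma^2$ is absorbed by $-n\gamma$. This gives, on $G$,
$$j\le\frac{na}m+\frac{C\zeta^2}{m^2}+\frac{CE_1}m-c(\dd+\gamma).$$
Multiply by $m$, subtract $nc_0j$, and divide by $m-nc_0$, which lies in $[m/2,2m]$. We get
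\begin{equation}\label{point}
j\le\frac{n(a-c_0j)}{m-nc_0}+\frac{C\zeta^2}{m^2}+\frac{CE_1}m-c(\dd+\gamma).
\end{equation}

Let $\omega=1/\max(m-nc_0,\epsilon R/4)$. At heavy points, $\omega=1/(m-nc_0)$. At light points of $G$, Lemma \ref{mass} gives $\gamma\ge L/m$ and $E_1\le1$. There the first three terms on the right of \eqref{point}, and also $\omega|a-c_0j|$, are $O(\gamma/L)$. So for large $L$, almost everywhere on $G$,
\begin{equation}\label{point2}
j\le n\omega(a-c_0j)+\frac{C\zeta^2}{(\epsilon R)^2}+\frac{CE_1}m1_{\rm heavy}-c(\dd+\gamma).
\end{equation}

\smallskip
\emph{The cost of the added mass.} Since $q_0$ has a symmetric kernel, $\int_ME_1=(\Lambda/R)\int_M\chi\bar m\le C\Lambda\epsilon\int_M\chi$. We also have $N_1(x)\ge c\Lambda\int_{B(x,2)}\chi$. If the last integral is not zero, then $m(x)\le C\Lambda\epsilon R$ by \eqref{harnack}. Since $N_1\le m$ everywhere,
$$\Delta\ge\int_M\frac{N_1}m\ge\frac c{\epsilon R}\int_M\chi(y)V(y,2)\,dy\ge\frac{c\eta}{\epsilon R}\int_T\chi .$$
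Also $|M\setminus T|\le\delta$. Since $m\ge\epsilon R/2$ at heavy points, we conclude that
\begin{equation}\label{cost}
\int_{\rm heavy}\frac{E_1}m\le\frac{C\Lambda}R\int_M\chi\le C\Lambda\Big(\frac\epsilon\eta+\frac1R\Big)\Delta .
\end{equation}

\smallskip
\emph{The first-order term.} We show that the weight $\omega$ varies slowly. We have
$$\lambda^{-1}\nabla m=\int\beta v\,dq+\int(1-\beta)v\,dq .$$
On $G$, let $O$ realize the minimum in the definition of $\dd$. The first integral is $O^{-1}\int w\,dq$, up to an error of size $Cm\sqrt\dd$. The second is $\int(1-\beta)v\,dq_0+O(N_1+E_1)$. So \eqref{mean} and Lemma \ref{lines}(i) give
$$|\nabla m|/m\le C\big(\sqrt\dd+\gamma+(\zeta+E_1)/m\big)\qquad\text{on }G.$$
On $\Omega\setminus G$, the left side is at most $C=C\sqrt\dd$.

The function $\omega'=\epsilon R\omega/4$ takes values in $[0,1]$. Its gradient vanishes where $m<\epsilon R/8$, and elsewhere it is at most $C|\nabla m|/m$. On $G$ we have $E_1/m\le1$, and at light points of $G$ we have $E_1/m\le\gamma$. Therefore \eqref{lower} and \eqref{cost} show that $\int_\Omega|\nabla\omega'|^2\le C\Delta$, once $\epsilon$ is small and $R$ is large. Now we apply Lemma \ref{lines}(iv) to $\omega'$. Since $|a|\le C$ and $|M\setminus G|\le\delta$, we obtain
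\begin{equation}\label{first}
\int_G\omega(a-c_0j)\le\frac{C\Delta}{\epsilon R}.
\end{equation}

\smallskip
\emph{Conclusion.} Integrate \eqref{point2} over $G$, and use \eqref{lower}, \eqref{cost}, and \eqref{first}. The result is
$$\Delta\le C\Big(\frac1L+\frac{\Lambda\epsilon}\eta+\frac\Lambda R+\frac1{\epsilon R}+\frac1{\epsilon^2R^{1/2}}\Big)\Delta .$$
The numbers $c_1$ and $\eta$ have been fixed in terms of $n$. We choose $L$, which determines $\Lambda$, then $\epsilon$, and finally $R_0(n)$, so that all the earlier requirements hold and the coefficient on the right is less than $1$ for $R\ge R_0(n)$. Then $\Delta=0$. So $dF$ is an isometry almost everywhere, and by continuity everywhere. Hence $F$ is a local isometry, and $g$ has constant curvature $-1$. \endproof

\begin{proof}[Proof of Theorem 1 and Corollary 1]
Passing to a double cover does not change the universal cover or the ratio of the volumes, so we may assume that $M$ is oriented. Write $\Vol(M,g)=t^n\Vol(M,hyp)$. We apply Theorem 2 to the identity map and the metric $t^{-2}g$. After scaling back, it says that
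$$V_{(\tilde M,\tilde g)}(R)\ge t^n\VH(R/t)\qquad\text{for }R\ge tR_0(n),$$
with equality only if $t^{-2}g$ is hyperbolic. If $t<1$, the right side is greater than $\VH(R)$. This proves the corollary and the inequality in Theorem 1. In the case of equality, $t=1$ and $g$ is hyperbolic. By Mostow rigidity, $g$ is isometric to $hyp$.
\end{proof}

\section{A question about small radii}

For $n\ge3$, Guth's conjecture remains open in the range $0<R<R_0(n)$. Our argument needs $R$ to be large for a definite reason. The loss in Lemma \ref{lines}(iv) is a dimensional constant times $\delta$, and we overcome it only after dividing by the mass of the kernel. For bounded $R$ we would have to compare two constants, and we do not know how to do that.

As Guth observed in \cite{Gu}, the conjecture for arbitrarily small radii implies Schoen's conjecture \cite{Sc} that $hyp$ minimizes volume among metrics of scalar curvature at least $-n(n-1)$. As far as we know, that problem is open for $n\ge4$. The following intermediate question has no such direct consequence for scalar curvature.

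\begin{ques}
Can the radius $R_0(n)$ in Theorem 1 be chosen independently of $n$?
\end{ques}

\end{document}
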